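\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cl}[Thm]{Claim}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem*{Ques}{Question}

\newcommand{\Cs}{C$^\ast$}
\newcommand{\IK}{\mathbb K}
\newcommand{\IM}{\mathbb M}
\newcommand{\IN}{\mathbb N}
\newcommand{\IS}{\mathbb S}
\newcommand{\IY}{\mathbb Y}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fM}{\mathfrak M}
\newcommand{\acts}{\curvearrowright}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}

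\title[Amenable actions on unital ill-behaved \Cs-algebras]
{Amenable actions of exact groups on unital ill-behaved simple \Cs-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every exact second countable locally compact group acts amenably on a unital simple separable nuclear \Cs-algebra with both a finite and an infinite projection, and also on one which is stably finite. Exactness is necessary in both cases. For non-amenable groups, both crossed products can be made simple with a finite and an infinite projection. We also show that every countable exact group acts amenably on a unital simple AF-algebra.
\end{abstract}
\maketitle

\section{Introduction}
A unital simple nuclear \Cs-algebra can be stably finite, purely infinite, or neither. The last possibility was discovered by R{\o}rdam \cite{Ror}, whose example contains both a finite and an infinite projection. Such algebras lie outside classification theory, and little is known about their symmetries.

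Suzuki \cite{Suzeq} found that non-amenable groups can act amenably on simple \Cs-algebras, and he has asked which groups and algebras occur (see \cite{Suzill}). This paper answers the following form of his question.

\begin{Ques}
For each of the three types above, which groups act amenably on a unital simple separable nuclear \Cs-algebra of that type?
\end{Ques}

\subsection*{Motivations}
A group acting amenably on a unital \Cs-algebra is exact (\cite{OS}, Corollary 3.6). For the purely infinite type there is no other obstruction (\cite{OS}; \cite{Suzf}, Theorem B). For the other two types, unitality has been the main difficulty.

For R{\o}rdam's type, Theorem 1 of \cite{Suzill} gives nuclear examples for all countable groups, but unital ones only for free groups. Theorem 2 there gives unital examples for all countable exact groups, on algebras which are not even exact. For the stably finite type, non-unital examples were built in \cite{Suzf}, \cite{SuzP}. Unital examples for free groups were found recently in \cite{SuzAF}.

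A second motivation concerns crossed products. Consider an amenable pointwise outer action of a countable non-amenable group on a unital simple separable nuclear \Cs-algebra $A$. If $A$ is $\cZ$-stable, then the crossed product is purely infinite (\cite{Gar}, Corollary D; see \cite{GG} for groups with non-abelian free subgroups). This fails for the unital nuclear examples of \cite{Suzill}, but there $A$ itself is already of R{\o}rdam's type. One would like to know whether it can fail when $A$ is stably finite.

\subsection*{Main results}
Throughout the paper, $G$ is a second countable locally compact group. An action $\alpha$ is \emph{pointwise outer} if $\alpha_g$ is not implemented by a unitary multiplier for any $g\neq e$.

\begin{Thm}\label{Thm:1}
Every $G$ admits an amenable pointwise outer action $G\acts A$ such that:
\begin{enumerate}[\upshape(i)]
\item $A$ and $A\rtimes G$ are simple, separable, nuclear, and satisfy the universal coefficient theorem (UCT).
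\item Each of $A$ and $A\rtimes G$ contains a nonzero finite projection and an infinite projection.
\item If $G$ is exact, then $A$ is unital.
\end{enumerate}
\end{Thm}

This contains Theorem 1 of \cite{Suzill}, and extends its unital part from free groups to the largest possible class. The next theorem shows that the crossed product can be of R{\o}rdam's type even when $A$ has a trace.

\begin{Thm}\label{Thm:2}
Every exact $G$ admits an amenable pointwise outer action $G\acts A$ such that:
\begin{enumerate}[\upshape(i)]
\item $A$ and $A\rtimes G$ are simple, separable, nuclear, and satisfy the UCT.
\item $A$ is unital and stably finite.
\item $A\rtimes G$ contains a nonzero finite projection. If $G$ is non-amenable, it also contains an infinite projection.
\end{enumerate}
\end{Thm}

Thus, for all three types, the answer to the Question is: precisely the exact groups. Moreover, for every countable non-amenable exact group, the pure infiniteness theorem quoted above becomes false if $\cZ$-stability is replaced by stable finiteness. An untwisted version of the same construction extends the AF theorem of \cite{SuzAF} to its optimal range among countable groups.

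\begin{Cor}\label{Cor:AF}
Every countable exact group admits an amenable action on a unital simple separable AF-algebra.
\end{Cor}

Our finite projections come from Euler class obstructions, a method due to Villadsen \cite{Vil} and R{\o}rdam \cite{Ror}. The maps $\rho_j$ and the matching argument in the proof of Theorem \ref{Thm:1} are adapted from \cite{Ror} and \cite{Suzill}. We place them in a Toeplitz--Pimsner algebra, following the use of these algebras in \cite{Kum} and \cite{OS}. This allows a compact base space, in which the spheres are indexed by a net in $G$. Theorem \ref{Thm:2} rests on a different construction, a twisted groupoid of decorated trees. For a groupoid model of R{\o}rdam's original algebra, see \cite{KM}.

\section{Preliminaries}
\subsection*{Notations}
We let $0\in\IN$. Fix a proper left invariant metric $d$ defining the topology of $G$ \cite{Str}, and write $B(g,r)$ for open balls. A subset of $G$ is \emph{$r$-separated} if distinct points in it have distance at least $r$. For $\delta,r>0$, a $\delta$-separated set has boundedly many points in each $r$-ball. By greedy colouring, it splits into finitely many $r$-separated sets.

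The closed subsets of a second countable locally compact space are given the Chabauty topology, which is compact and metrizable. Line bundles are Hermitian, and over compact spaces we identify them with their modules of sections.

\subsection*{Facts}
We use the following known results.
\begin{enumerate}[(F1)]
\item An action $G\acts D$ is amenable if there is a non-degenerate equivariant homomorphism from $C_0(Y)$ into the central multipliers of $D$, where $Y$ is an amenable $G$-space. Amenability passes to quotients, extensions and inductive limits. It also passes from the fixed point algebra of a commuting circle action to the whole algebra (\cite{OS}, Proposition 3.7 and Theorem 5.1). For amenable actions, the full and reduced crossed products agree, and they are nuclear if $D$ is \cite{BEW}. An exact $G$ acts amenably on a compact metrizable space \cite{BCL}, \cite{Ana}.

\item Let $F$ be a separable correspondence over a separable \Cs-algebra $D$. Its Toeplitz--Pimsner algebra $\cT(F)$, generated by $D$ and creation operators $t(\xi)$, is KK-equivalent to $D$ and is nuclear if $D$ is \cite{Pim}, \cite{Kat}. If $F$ is equivariant, then $\cT(F)\rtimes G\cong\cT(F\rtimes G)$ (\cite{BKQR}, Section 3). If $F=\bigoplus_jF_j$, a representation of $\cT(F)$ on $\fH$ is faithful provided that $D$ acts faithfully on $(\sum_{j\in J}t(F_j)\fH)^\perp$ for every finite $J$ (\cite{FR}, Theorem 3.1).

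\item Let $\cL$ be a Fell line bundle over a second countable Hausdorff \'etale groupoid $\cG$. If $\cG$ is minimal and some unit has trivial isotropy, then $\mathrm C^\ast_{\rm r}(\cG,\cL)$ is simple \cite{Arm}. If $\mathrm C^\ast_{\rm r}(\cG,\cL)$ is nuclear, then it satisfies the UCT \cite{BL} and $\cG$ is amenable \cite{Tak}, so the full and reduced algebras agree \cite{SW}.

\item An infinite projection in a simple \Cs-algebra is properly infinite \cite{Cun}. A unital stably finite nuclear \Cs-algebra has a tracial state \cite{BH}, \cite{Haa}.
\end{enumerate}

The first lemma is R{\o}rdam's finiteness argument, stated for Hilbert modules.

\begin{Lem}\label{Lem:Euler}
Let $Z$ be a compact metrizable space, and let a simple \Cs-algebra $D$ act on a Hilbert $C(Z)$-module $\fM$. Let $q\in D$ be a projection such that $q\fM\cong\bigoplus_{i\in I}L_i$ for a non-empty family of line bundles. If $\prod_{i\in J}c_1(L_i)\neq0$ for every finite $J\subset I$, then $q$ is nonzero and finite.
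\end{Lem}
\begin{proof}
Suppose $q$ is infinite. By (F4), $(q\fM)^{\oplus k}$ embeds isometrically in $q\fM$ for all $k$. For large $k$, the bundle $L_i^{\oplus k}$ has a nowhere vanishing section. Hence $q\fM$ contains $\xi$ with $\langle\xi,\xi\rangle=1$. For a large finite $J$, the component of $\xi$ in $\bigoplus_{i\in J}L_i$ vanishes nowhere. The Euler class $\prod_{i\in J}c_1(L_i)$ of this bundle is then zero, a contradiction.
\end{proof}

\begin{Lem}\label{Lem:simple}
Let $F=\bigoplus_{j\in\IN}F_j$ be a correspondence over $D$. Suppose that for each nonzero $b\in D$ and each nonzero representation of $D$ on a Hilbert space $\fH$, the element $b$ acts as a nonzero operator on $F_j\otimes_D\fH$ for infinitely many $j$. Then $\cT(F)$ is simple.
\end{Lem}
\begin{proof}
A nonzero representation of $\cT(F)$ on $\fH$ is nonzero on $D$. The closed spans of the sets $t(F_j)\fH$ are mutually orthogonal, and $D$ acts on the $j$th one as on $F_j\otimes_D\fH$. So the representation is faithful by (F2).
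\end{proof}

A \emph{twisted graph} over $Y$ consists of a space $\hat Y$ of edges, a local homeomorphism $s\colon\hat Y\to Y$, a continuous map $r\colon\hat Y\to Y$, and a line bundle $L$ over $\hat Y$. Here both spaces are second countable and locally compact. The compactly supported sections of $L$ complete to a correspondence $E$ over $C_0(Y)$, with
\[
f\xi f'=(f\circ r)\,\xi\,(f'\circ s),\qquad
\langle\xi,\xi'\rangle(y)=\sum_{s(\eta)=y}\langle\xi(\eta),\xi'(\eta)\rangle.
\]
Let $\pi_y$ be the representation of $\cT(E)$ on the fibre at $y$ of the Fock module $\bigoplus_nE^{\otimes n}$. The family $(\pi_y)_y$ is faithful. The fibre is the direct sum of the lines $L_{\eta_n}\otimes\dots\otimes L_{\eta_1}$ over all \emph{paths from $y$}, that is, sequences with $s(\eta_1)=y$ and $s(\eta_{k+1})=r(\eta_k)$. Functions act by evaluation at the endpoint $r(\eta_n)$, which is $y$ for the empty path. The operators $t(\xi)$ append an edge.

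The first assertion of the next lemma is due to \cite{OS}; we recall the short argument.

\begin{Lem}\label{Lem:graph}
Suppose that $G$ acts on a twisted graph and that $G\acts Y$ is amenable. Then the induced action $\alpha\colon G\acts\cT(E)$ is amenable. If $gy\neq y$, then $\alpha_g$ is outer on every equivariant quotient of $\cT(E)$ through which $\pi_y$ factors.
\end{Lem}
\begin{proof}
The fixed point algebra of the gauge action is an equivariant inductive limit of iterated extensions of the algebras $\IK(E^{\otimes n})$. On each of these, $C_0(Y)$ acts centrally by right multiplication. Thus $\alpha$ is amenable by (F1).

The joint kernel of the operators $\pi_y(t(\xi))^\ast$ is the line of the empty path, where $C_0(Y)$ acts by evaluation at $y$. For $\pi_y\circ\alpha_g$ the joint kernel is the same line, with evaluation at $g^{-1}y$. So these two representations are inequivalent.
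\end{proof}

We shall freely replace an action on $A$ by its amplification on $\IM_k(A)$. This preserves amenability and pointwise outerness.

\section{Ingredients of the first construction}\label{section:ing}
Put $Z:=(\IS^2)^\IN$. Let $H$ be the Hopf bundle over $\IS^2$, the range of the Bott projection $p\in\IM_2(C(\IS^2))$.

\begin{description}
\item[An amenable $G$-space $X$]
If $G$ is exact, let $X$ be a compact metrizable amenable $G$-space. Otherwise, take an open almost connected subgroup $G_1\subset G$ and a closed amenable cocompact subgroup $P\subset G_1$ (see \cite{Ana}, Section 3), and put $X:=G/P$. In both cases, every compact subset of $X$ lies in a compact open one.

\item[The base space $Y$]
A \emph{net} is a $1$-separated set $\Lambda\subset G$ with $d(g,\Lambda)\leq1$ for all $g\in G$. Any maximal $1$-separated set is a net. Let $\Omega$ be the set of pairs $(\Lambda,z)$, where $\Lambda$ is a net and $z\colon\Lambda\to Z$ assigns a \emph{mark} to each of its points. Passing to graphs identifies $\Omega$ with a closed subspace of the Chabauty space of $G\times Z$. So $\Omega$ is a compact $G$-space under left translation. Put
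\[Y:=X\times\IS^2\times\Omega,\]
with the trivial action on $\IS^2$. The \emph{sphere coordinates} of $y=(x,w,\Lambda,z)$ are indexed by $I(\Lambda):=\{\ast\}\sqcup(\Lambda\times\IN)$: they are $w$ and the points $z(\lambda)_n$. We write $\Lambda_y$ for the net of $y$, and set $\Sigma:=\{y\in Y:e\in\Lambda_y\}$.

\item[Points $y_j$ and finite sets $W_j$]
Choose $y_j=(x_j,w_j,\Lambda_j,z_j)\in Y$, $j\in\IN$, such that every tail of the sequence is dense and $e\in\Lambda_0$. Put $W_0:=\emptyset$, and for $j\geq1$ put
\[W_j:=\{\ast\}\cup\{(\lambda,n):\lambda\in\Lambda_j\cap B(e,j),\ n\leq j\}\subset I(\Lambda_j).\]

\item[Maps $\rho_j\colon Z\to Y$]
Fix an injection
\[\nu\colon\{(j,c):j\in\IN,\ c\in I(\Lambda_j)\}\to\IN\setminus\{0\}.\]
Obtain $\rho_j(\zeta)$ from $y_j$ by replacing its $c$th sphere coordinate with $\zeta_{\nu(j,c)}$, for every $c\notin W_j$. If $y_j\to y$ along a subsequence, then $\rho_j(\zeta)\to y$ uniformly in $\zeta$ along that subsequence. Hence
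\begin{equation}\label{eq:dense}
\text{each non-empty open set contains $\rho_j(Z)$ for infinitely many $j$.}
\end{equation}

\item[Correspondences $E_j$]
Let $\hat Y:=\{(y,\lambda):\lambda\in\Lambda_y\}\subset Y\times G$. Since nets are separated, $s(y,\lambda):=y$ is a surjective local homeomorphism. The map $(\lambda,y)\mapsto(\lambda y,\lambda)$ identifies $\hat Y$ equivariantly with $G\times\Sigma$, where $G$ acts on the first factor. For $y=(x,w,\Lambda,z)$, put
\[
r_j(y,\lambda):=\lambda\cdot\rho_j(z(\lambda)),\qquad
(L_j)_{(y,\lambda)}:=\bigotimes_{c\in W_j}H_{z(\lambda)_{\nu(j,c)}}.
\]
Then $(\hat Y,s,r_j,L_j)$ is an equivariant twisted graph. Let $E_j$ be its correspondence, and put $E:=\bigoplus_{j\in\IN}E_j$. Note that $L_0$ is trivial.
\end{description}

\section{Theorem \ref{Thm:1}}
\begin{proof}[Proof of Theorem \ref{Thm:1}]
Put $A:=\cT(E)$, with the induced action $\alpha$. If $G$ is exact, then $Y$ is compact and $A$ is unital. A point of $\Sigma$ whose mark at $e$ differs from all its other marks has trivial stabilizer. So $\alpha$ is amenable and pointwise outer by Lemma \ref{Lem:graph}. The algebra $C_0(Y)\rtimes G$ is nuclear, and it satisfies the UCT by Tu's theorem on amenable groupoids \cite{Tu}. By (F2), both $A$ and $A\rtimes G$ are separable, nuclear, and satisfy the UCT.

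We realize the regular representation induced from $\pi$ on $L^2(G,\fH)$, where $a$ acts at $g$ by $\pi(\alpha_g(a))$ and $G$ acts by the right regular representation. Let $\Ind_y$ be the representation of $C_0(Y)\rtimes G$ on $L^2(G)$ induced from evaluation at $y$.

\begin{Cl}
The algebras $A$ and $A\rtimes G$ are simple.
\end{Cl}
We apply Lemma \ref{Lem:simple} twice. First let $0\neq b\in C_0(Y)$, and let $y$ lie in the support of a representation of $C_0(Y)$ on $\fH$. Pick $\lambda\in\Lambda_y$. By (\ref{eq:dense}), $b(r_j(y,\lambda))\neq0$ for infinitely many $j$. For such $j$, some $\xi\in E_j$ has $\langle b\xi,b\xi\rangle(y)>0$, so $b$ is nonzero on $E_j\otimes\fH$. Thus $A$ is simple.

Next let $0\neq b\in C_0(Y)\rtimes G$. The set $\{y:\Ind_y(b)\neq0\}$ is open and non-empty, so it contains $\rho_j(Z)$ for infinitely many $j$. Fix such a $j$, and a nonzero non-degenerate representation of $C_0(Y)\rtimes G$ on $\fH$. Then $(E_j\rtimes G)\otimes\fH\cong E_j\otimes_{C_0(Y)}\fH$. This space is nonzero, as $s$ is surjective, and it carries a non-degenerate representation of
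\[C_0(\hat Y)\rtimes G\cong C_0(\Sigma,\IK(L^2(G))).\]
The element $b$ acts through the multiplier $y\mapsto\Ind_{r_j(y,e)}(b)$ of this algebra. The multiplier is nonzero at every $y\in\Sigma$, because $r_j(y,e)\in\rho_j(Z)$. Hence it is nonzero in every nonzero non-degenerate representation. So $A\rtimes G\cong\cT(\bigoplus_jE_j\rtimes G)$ is simple.

\medskip
Let $\fM$ be the pull-back of the Fock module along $\rho_0\colon Z\to Y$. The paths from $\rho_0(\zeta)$ are indexed, independently of $\zeta$, by the words
\[\omega=(\lambda_1,j_1,\dots,\lambda_n,j_n),\qquad\lambda_i\in\Lambda_{j_{i-1}},\quad j_0:=0.\]
The path $\omega$ ends at $\lambda_1\cdots\lambda_n\cdot y_\omega(\zeta)$. Here $y_\emptyset=\rho_0$, and $y_{(\omega,\lambda,j)}(\zeta)$ is $\rho_j$ applied to the mark of $y_\omega(\zeta)$ at $\lambda$. For $c\in I(\Lambda_{j_n})$, let $H_{\omega,c}$ be the pull-back of $H$ by the $c$th sphere coordinate of $y_\omega$. Then $\fM=\bigoplus_\omega L_\omega$, where $L_\emptyset$ is trivial and
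\[L_{(\omega,\lambda,j)}=L_\omega\otimes\bigotimes_{c\in W_j}H_{\omega,(\lambda,\nu(j,c))}.\]
Call an index $c$ \emph{terminal} if it is $\ast$ or has the form $(\lambda,0)$.

\begin{Cl}\label{Cl:Hall}
For every finite set $J$ of pairs $(\omega,c)$ with $c$ terminal, one has $\prod_{(\omega,c)\in J}c_1(L_\omega\otimes H_{\omega,c})\neq0$.
\end{Cl}
Let $u_k$ be the pull-back of $c_1(H)$ by the $k$th coordinate of $Z$. The square-free monomials in the $u_k$ form a basis of the \v Cech cohomology of $Z$. Every sphere coordinate of $y_\omega$ is either constant or a coordinate of $Z$. So each $c_1(H_{\omega,c})$ is either $0$ or some $u_k$. Define
\[k(\emptyset,c):=\nu(0,c),\qquad k((\omega,\lambda,j),c):=k(\omega,(\lambda,\nu(j,c))).\]
The bundle $L_{(\omega,\lambda,j)}\otimes H_{(\omega,\lambda,j),c}$ is the tensor product of $L_\omega\otimes H_{\omega,(\lambda,\nu(j,c))}$ with further bundles $H_{\omega,c'}$. Indeed, $H_{\omega,(\lambda,\nu(j,c))}$ appears in $L_{(\omega,\lambda,j)}$ if $c\in W_j$, and equals $H_{(\omega,\lambda,j),c}$ otherwise. By induction, $c_1(L_\omega\otimes H_{\omega,c})$ is a non-negative combination of the $u_k$, in which $u_{k(\omega,c)}$ has a positive coefficient.

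It therefore suffices to show that $k$ is injective on $J$. One has $k(\omega,c)=\nu(0,a_0)$, where $a_n:=c$ and $a_{i-1}:=(\lambda_i,\nu(j_i,a_i))$. As $\nu$ is injective, this number determines $a_0,\lambda_1,j_1,a_1,\dots$ in turn. As $\nu$ omits $0$, the first terminal index reached is $a_n$. This proves Claim \ref{Cl:Hall}.

\medskip
Choose a compact open set $X_0\subset X$ containing $B(e,2)x_0$. Let $\theta\in C_0(Y)$ be the characteristic function of $X_0\times\IS^2\times\Omega$.

\begin{Cl}
The algebra $\IM_2(A)$ has a nonzero finite projection and an infinite projection.
\end{Cl}
Put $q(y):=\theta(y)p(w)$ for $y=(x,w,\Lambda,z)$. The range of $q$ on $\fM^2$ is the sum of the bundles $L_\omega\otimes H_{\omega,\ast}$ over a set of words containing $\emptyset$. So $q$ is nonzero and finite, by Claim \ref{Cl:Hall} and Lemma \ref{Lem:Euler}.

Take $\varphi\in C_c(G)_+$ which is supported in $B(e,2)$ and is positive where $d(\cdot,e)\leq1$. Define $\xi\in E_0$ by
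\[\xi(y,\lambda):=\theta(y)\varphi(\lambda)\Big(\sum_{\lambda'\in\Lambda_y}\varphi(\lambda')^2\Big)^{-1/2}.\]
Then $t(\xi)^\ast t(\xi)=\theta$, and $\theta t(\xi)=t(\xi)$ by the choice of $X_0$. Unlike $\theta$, the projection $t(\xi)t(\xi)^\ast$ vanishes on all empty paths. Hence $\theta$ is infinite.

\begin{Cl}
The algebra $\IM_2(A\rtimes G)$ has a nonzero finite projection and an infinite projection.
\end{Cl}
Take $\psi\in C_c(G)_+$ supported in $B(e,1/4)$ with $\|\psi\|_2=1$, and put $\psi_\lambda:=\psi(\lambda^{-1}\,\cdot\,)$. These vectors are orthonormal when $\lambda$ runs through a net. For $f\in C_c(\Sigma)$, define $\kappa(f)\in C_c(G\times Y)\subset C_0(Y)\rtimes G$ by
\[\kappa(f)(g,y):=\Delta(g)^{-1/2}\sum_{\lambda\in\Lambda_y}f(\lambda^{-1}y)\psi(\lambda^{-1})\psi(\lambda^{-1}g),\]
where $\Delta$ is the modular function. The operator $\Ind_y(\kappa(f))$ has the kernel $(g,h)\mapsto\Delta(g^{-1}h)^{1/2}\kappa(f)(g^{-1}h,g^{-1}y)$. Thus
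\[\Ind_y(\kappa(f))=\sum_{\lambda\in\Lambda_y}f(\lambda^{-1}y)\,|\psi_\lambda\rangle\langle\psi_\lambda|.\]
In particular $\kappa$ is a $\ast$-homomorphism.

Apply $\kappa$ entrywise to the function $y\mapsto\theta(y)p(z(e)_0)$ on $\Sigma$. The range of the resulting projection on $L^2(G)\otimes\fM^2$ is the sum of the bundles $L_\omega\otimes H_{\omega,(\lambda,0)}$ over a set of pairs $(\omega,\lambda)$ containing $(\emptyset,e)$. By Claim \ref{Cl:Hall} and Lemma \ref{Lem:Euler}, this projection is nonzero and finite in $\IM_2(A\rtimes G)$.

We show that $\Theta:=\kappa(\theta|_\Sigma)$ is infinite. Take $\chi\in C_c(G)$ supported in $B(e,1/2)$ and equal to $1$ on $B(e,1/4)$. Define $\xi'\in E_0$ by $\xi'(y,\lambda):=\chi(\lambda)\theta(\lambda^{-1}y)$. In the regular representation induced from $\pi_y$, the range of $\Theta$ is spanned by the vectors $\psi_\lambda\otimes v$, where $v$ lies on a path ending at some $y'$ with $\lambda\in\Lambda_{y'}$ and $\theta(\lambda^{-1}y')=1$. For $g\in\supp\psi_\lambda$ and $\lambda'\in\Lambda_{y'}$, one has $\chi(g^{-1}\lambda')=\delta_{\lambda,\lambda'}$. So $t(\xi')$ acts on such a vector by appending the edge $(y',\lambda)$ of $E_0$. The new path ends in $\lambda\rho_0(Z)$. Since $e\in\Lambda_0$ and $x_0\in X_0$, the new vector is again in the range of $\Theta$.

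Hence $V:=t(\xi')\Theta$ satisfies $V^\ast V=\Theta$ and $VV^\ast\leq\Theta$. Looking at the empty path from $y_0$, we get $VV^\ast\neq\Theta$. This proves the claim, and the action on $\IM_2(A)$ has all the required properties.
\end{proof}

\section{Theorem \ref{Thm:2}}
From now on $G$ is exact. The algebra above has no tracial state because distant group elements always use different edges. We now allow one edge to serve many group elements. Trees in which edges are heavily shared will give a trace. Trees in which they are hardly shared will give the Euler class obstruction. Both kinds will lie in one minimal system.

Sharing requires an amenable space with an irreducibility property. For free groups, a related interpolation argument appears in \cite{SuzAF}, and the use of irreducibility to produce minimal commuting dynamics appears in \cite{FSZ}.

\begin{Lem}\label{Lem:irr}
There is a compact metrizable amenable $G$-space $X$ with the following property. For each non-empty open $V\subset X$ there is $r>0$ such that $\bigcap_{c\in C}cV\neq\emptyset$ for every $r$-separated $C\subset G$. If $G$ is discrete, $X$ can be chosen zero-dimensional.
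\end{Lem}
\begin{proof}
Let $n\geq1$ and $\epsilon:=n^{-2}$. Take a compact amenable $G$-space $X'$. By Proposition 2.2 of \cite{Ana}, there are a compact $K\subset G$ and a norm continuous map $m\colon X'\to\Prob(G)\cap L^1(G)$, with values supported in $K$, such that
\[\beta(g):=\sup_{x\in X'}\|m(gx)-gm(x)\|\]
is at most $\epsilon$ on $B(e,n)$. The function $\beta$ is continuous and $\beta(e)=0$. Let $X_n$ be the convex set of all maps $\mu\colon G\to\Prob(G)$ with $\supp\mu_g\subset gK$ and
\begin{equation}\label{eq:Lip}
\|\mu_g-\mu_h\|\leq\beta(g^{-1}h)+\epsilon d(g,h)\qquad(g,h\in G).
\end{equation}
Fix $x'\in X'$. Then $\mu^0_g:=gm(g^{-1}x')$ satisfies (\ref{eq:Lip}) even without the last term. By equicontinuity, $X_n$ is compact and metrizable for pointwise weak-$\ast$ convergence, and $(h\mu)_g:=h\mu_{h^{-1}g}$ is a continuous action. For $h\in B(e,n)$ we have $\|(h\mu)_e-h\mu_e\|\leq2/n$. Hence $X:=\prod_nX_n$ is amenable.

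The required property passes to products, so consider a non-empty open $V\subset X_n$. Moving a point of $V$ slightly towards $\mu^0$, we find $\mu'\in V$ which satisfies (\ref{eq:Lip}) with $\epsilon-\delta$ in place of $\epsilon$, for some $0<\delta<\epsilon$. For some $a>0$, the set $V$ contains all elements agreeing with $\mu'$ on $B(e,a)$. Choose a $(\delta/2)$-Lipschitz function $f\colon G\to[0,1]$ which is $1$ on $B(e,a)$ and vanishes outside some $B(e,b)$. Let $C$ be $(2b+2/\epsilon)$-separated, and put
\[\mu_g:=\mu^0_g+\sum_{c\in C}f(c^{-1}g)\big((c\mu')_g-\mu^0_g\big).\]
If at most one $c$ contributes to $\mu_g$ and $\mu_h$ together, then
\[\|\mu_g-\mu_h\|\leq\beta(g^{-1}h)+(\epsilon-\delta)d(g,h)+\delta d(g,h).\]
Otherwise $\epsilon d(g,h)\geq2$ and (\ref{eq:Lip}) is trivial. So $\mu\in X_n$, and $c^{-1}\mu\in V$ for all $c\in C$.

Suppose $G$ is discrete. Take a countable invariant Boolean algebra of regular open subsets of $X$ which contains a base. Its Stone space maps equivariantly onto $X$, and each of its non-empty open sets contains the preimage of a non-empty open subset of $X$. So it inherits both properties.
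\end{proof}

\subsection*{Trees}
A \emph{name} is a triple $(g,j,i)$ with $g\in G$, $j\geq1$ and $i\in\IN$. It has \emph{position} $g$, \emph{level} $j$, and \emph{kind} $(j,i)$. A set of names is \emph{bounded} if it has finitely many kinds and its positions are bounded. Integers $0=m_0\leq m_1\leq\cdots$ will be chosen below.

By a \emph{tree} we mean a graph-theoretic tree whose edges are oriented from parent to child, in which each vertex has at most one parent, with the following decorations.
\begin{itemize}
\item Each vertex $v$ has a label $x_v\in X$.
\item Each edge has a non-empty set of names. No name is on two edges leaving the same vertex. The positions of all names of kind $(j,i)$ leaving a given vertex form a $(1/j)$-separated set.
\item Each edge has a \emph{colour} in $\CP^\infty$. The colour lies in $\CP^{m_j}$ if the edge has a name of level $j$.
\end{itemize}
A vertex without a parent, if there is one, is the \emph{root}. A tree is \emph{finite} if it has finitely many vertices; its edges may still have infinitely many names. An automorphism of a tree which fixes a vertex is trivial. The group $G$ acts on trees by translating positions and labels, and it fixes colours.

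Let $\IY$ be the set of isomorphism classes of pointed trees $(T,o)$. A \emph{walk} starts at $o$, and at each step it crosses an edge, in either direction, using one of its names. Fix the length of a walk and the kinds and directions of its steps. The \emph{record} of such a walk lists the positions, labels and colours along it, and tells which of its vertices coincide. The records form a closed subset of the product of a power of $G$ with a compact space, and their position parts are uniformly separated. These countably many closed sets determine $(T,o)$. We give $\IY$ the topology of their Chabauty convergence.

The space $\IY$ is compact and metrizable. Indeed, suppose that all sets of records converge along a sequence of pointed trees. By separation, each limit record is approximated by an eventually unique walk. Whether two such walks have the same endpoint is eventually constant, since it can be read from the record of a concatenation. So the limit records glue to a pointed tree, which is the limit of the sequence.

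The action $G\acts\IY$ is continuous, and it is amenable because $(T,o)\mapsto x_o$ is continuous and equivariant. Let $\IY_n$ consist of the pointed trees of \emph{level at most $n$}, meaning that all their names have level at most $n$. For $y\in\IY$, define $y|n\in\IY_n$ by deleting the names of higher level, then the nameless edges, and keeping the component of $o$. The maps $y\mapsto y|n$ generate the topology of $\IY$.

Let $\sigma$ move the base point to its parent. Consider the open set where the edge entering $o$ has a name of kind $(j,i)$ with position in a given ball of radius $1/(2j)$. The map $\sigma$ takes it homeomorphically onto the open set where an edge leaving $o$ has such a name. Thus $\sigma$ is an equivariant local homeomorphism with open domain. Its Deaconu--Renault groupoid \cite{Ren} is second countable, Hausdorff and \'etale. The arrows are the classes of triples $(T,v',v)$, with source $(T,v)$ and range $(T,v')$.

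\subsection*{Patterns and rules}
A \emph{slot} is a pair $(v,a)$ of a vertex and a name. It is \emph{occupied} if an edge leaving $v$ has the name $a$, and then $va$ denotes the child. A \emph{pattern} $P=(S,R)$ consists of a finite tree $S$, whose labels are replaced by non-empty subsets $X_v\subset X$, and a set $R$ of \emph{reserved} slots containing all the occupied ones. It has level at most $n$ if all names in $R$ do.

We say that $P$ \emph{occurs} at a vertex $w$ of a tree $T$ if there is an injection $\iota$ from the vertices of $S$ to those of $T$, sending the root to $w$, such that:
\begin{itemize}
\item $x_{\iota v}\in X_v$ for all $v$;
\item for $(v,a)\in R$, the slot $(\iota v,a)$ is occupied if and only if $(v,a)$ is. In that case $(\iota v)a=\iota(va)$, and the two edges have the same colour.
\end{itemize}
The occurrence \emph{uses} the slots $(\iota v,a)$ with $(v,a)\in R$. Occurrence in a pattern is defined in the same way, with $X_{\iota v}\subset X_v$.

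For each $j\geq1$ we shall choose a pattern $P_j$ of level less than $j$, and an integer $\ell_j$. They determine two $G$-invariant rules.
\begin{description}
\item[$(\mathrm A_j)$] If an edge has the name $(g,j,0)$, then it has no name of level less than $j$, and $gP_j$ occurs at its child.
\item[$(\mathrm B_j)$ at $(v,g)$] There is a directed path of length at most $\ell_j$, possibly zero, from a vertex $v'$ to $v$, with the following properties. Some slot $(v',(h,j,0))$ with $d(h,g)\leq1/j$ is occupied. Each edge of the path has a name $(h',j,i)$ with $1\leq i\leq\ell_j$ and $d(h',g)\leq1/j$.
\end{description}
A tree is \emph{admissible} if all these rules hold, at all $(v,g)$. It is \emph{$n$-admissible} if it has level at most $n$ and the rules hold for $j\leq n$.

A pattern is \emph{consistent} if every $(\mathrm A_j)$ holds in it through occurrences using only reserved slots, and $(\mathrm B_j)$ holds at $(v,g)$ whenever $(v,(g,j,0))$ is reserved. A \emph{seed} is a consistent pattern whose sets $X_v$ are open and whose reserved names form a bounded set. A seed has finitely many occupied slots. A seed of level at most $n$ \emph{forces} a set $U\subset\IY_n$ if it has a vertex $o$ with the following property: whenever the seed occurs at the root of a tree $T$ of level at most $n$, one has $(T,\iota o)\in U$.

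At levels at most $n$, all these notions involve only the choices made for $j\leq n$. So we may make the choices by induction on $j$. Fix a countable base of each $\IY_n$ once that space is defined. Assign to each $j$ a pair $(n,U)$, with $n<j$ and $U$ in the base of $\IY_n$, so that every such pair is assigned to infinitely many $j$. The data of level $j$ are as follows.
\begin{enumerate}[(D1)]
\item $P_j$ is a seed of level at most $n$ which forces $U$, if there is one. Otherwise $P_j$ is a single vertex with label set $X$ and no reserved slots.
\item $m_j$ is $m_{j-1}+1$ plus the number of occupied slots of $P_j$.
\item We choose $r_j>0$ and, for each non-empty $r_j$-separated $C\subset G$, a finite $(j-1)$-admissible tree $F_j(C)$ such that $gP_j$ occurs at its root for all $g\in C$.
\item We choose a maximal $(1/j)$-separated set $N_j\subset G$, and a finite partition $\mathcal C_j$ of $N_j$ into $r_j$-separated sets. Then $\ell_j$ is the total number of vertices of the trees $F_j(C)$, $C\in\mathcal C_j$.
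\end{enumerate}
Only (D3) needs justification, which the next lemma provides.

A \emph{$j$-filling} at a vertex $v$ is a set $N\subset G$ which is maximal subject to two conditions: no slot $(v,(g,j,0))$ with $g\in N$ is reserved, and $N$ together with the positions of kind $(j,0)$ already leaving $v$ is $(1/j)$-separated. Once the slots $(v,(g,j,0))$, $g\in N$, have been occupied, maximality shows that $(\mathrm B_j)$ holds at $(v,h)$ whenever $(v,(h,j,0))$ is unreserved.

\begin{Lem}\label{Lem:finite}
Suppose that the data of levels at most $n$ have been chosen. Then every consistent pattern of level at most $n$ occurs at the root of a finite $n$-admissible tree. Moreover, {\rm(D3)} can be fulfilled for $j=n+1$.
\end{Lem}
\begin{proof}
Let $(S,R)$ be the pattern, and pick labels $x_v\in X_v$. Only the slots in $R$ count as reserved. To \emph{attach $F_j(C)$ to $v$} means to join $v$ to the root of a new copy of $F_j(C)$, by an edge with the names $(g,j,0)$, $g\in C$, and with colour in $\CP^0$. For $j=1,\dots,n$ in turn, enlarge the current finite tree in two steps.
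\begin{enumerate}
\item At each current vertex $v$, split a $j$-filling into finitely many non-empty $r_j$-separated sets $C$, and attach each $F_j(C)$ to $v$.
\item To each vertex $v'$ created in step (1), attach $F_j(C)$ for all $C\in\mathcal C_j$. This creates $\ell_j$ edges for each $v'$. Number them $1,\dots,\ell_j$, and give the $i$th one the additional names $(g,j,i)$, $g\in N_j$.
\end{enumerate}
The tree remains finite. The rule $(\mathrm B_j)$ now holds at the old vertices, by consistency and the choice of fillings. It holds at each vertex $v'$ from step (1) because $N_j$ is maximal. It holds at the vertices from step (2) through the path from $v'$. The rules $(\mathrm B_i)$ with $i<j$ hold in the attached copies, and enlarging a tree never destroys them at existing vertices.

The occurrences required by the rules $(\mathrm A_i)$ inside $S$ use reserved slots, which are never changed. Those required inside a copy of $F_j(C)$, or by the edge attaching it, use only slots of level less than $j$ in that copy. These are not changed either. No edge receives a new name of lower level than its existing ones. So the final tree is $n$-admissible, and $(S,R)$ occurs at its root.

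Now let $P_{n+1}=(S,R)$. Choose $r_{n+1}$ so large that it serves in Lemma \ref{Lem:irr} for all the sets $X_v$, and that the positions in $gR$ have distance at least $1$ from those in $hR$ whenever $d(g,h)\geq r_{n+1}$. Given $C$, form a pattern on the vertices and coloured edges of $S$ as follows. Each edge gets all $C$-translates of its names, the reserved set is $\bigcup_{g\in C}gR$, and the label sets are $\bigcap_{g\in C}gX_v$. As the sets $gR$ are disjoint, this pattern is consistent, and each $gP_{n+1}$ with $g\in C$ occurs at its root using reserved slots. The first part of the lemma gives $F_{n+1}(C)$.
\end{proof}

\begin{Lem}\label{Lem:seed}
Every neighbourhood $U\subset\IY_n$ of a pointed $n$-admissible tree $(T,o)$ is forced by a seed of level at most $n$.
\end{Lem}
\begin{proof}
There are $k\in\IN$ and a bounded set $K$ of names of level at most $n$ with the following property. A pointed tree in $\IY_n$ lies in $U$ if its walks of length at most $k$ with names in $K$ have the same records as those of $(T,o)$, up to small changes of the labels. Let $S_0$ be the finite set of vertices on these walks in $T$. If the top vertex of $S_0$ has a parent, add the parent to $S_0$. Let $R$ consist of $S_0\times K$ and, if a parent was added, one occupied slot leading from it to the former top vertex.

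For $j=n,n-1,\dots,1$, enlarge $R$ twice. First, for each $(v,(g,j,0))\in R$, add the occupied slots of a witness for $(\mathrm B_j)$ at $(v,g)$ in $T$. These slots lie at finitely many vertices and have bounded names, so there are finitely many of them. The new slots of kind $(j,0)$ are occupied, so they witness $(\mathrm B_j)$ for themselves. Second, for each of the finitely many occupied slots $(v,(g,j,0))\in R$, add the slots used by the occurrence of $gP_j$ at its child. These have bounded names of level less than $j$.

The occupied slots of the final set $R$ span a finite subtree $S$ containing $S_0$. Keep only the names given by these slots. Let $X_v$ be open neighbourhoods of the labels $x_v$, small enough for the choice of $K$ and for the finitely many occurrences above to persist. This is possible since the label sets of the $P_j$ are open. Then $(S,R)$ is a seed.

Suppose it occurs at the root of a tree $T'$ of level at most $n$, and let $v$ lie on one of the walks considered. The downward steps from $v$ and from $\iota v$ with names in $K$ match, because $S_0\times K\subset R$. If $v$ has a parent in $T$, then that parent is in $S_0$, and so the upward steps match too. If not, then $\iota v$ is the root of $T'$ and there are no upward steps. Hence $(T',\iota o)\in U$.
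\end{proof}

A consistent pattern can also be completed without new sharing. Pick its labels. For every vertex $v$, every $j\geq1$, and every $g$ in a $j$-filling at $v$, join $v$ to the root of a separate copy of $gP_j$ by an edge with the single name $(g,j,0)$. We call this a \emph{free edge} of level $j$. Each copy keeps the reserved slots of $gP_j$. Repeat the procedure at the new vertices, and continue indefinitely. The resulting tree is a \emph{free completion} of the pattern.

Reserved slots are never changed in this process, and free edges occupy only unreserved slots. Therefore a free completion is admissible \emph{for every choice of colours in $\CP^{m_j}$ on its free edges of level $j$}.

\begin{proof}[Proof of Theorem \ref{Thm:2}]
Let $Y\subset\IY$ be the closure of the set of pointed admissible trees. It is invariant under $G$ and under changes of the base point. Let $\cG$ be the Deaconu--Renault groupoid of $\sigma$ on $Y$. To an arrow $(T,v',v)$ assign the tensor product of the tautological lines over the colours along the geodesic from $v$ to $v'$, taking the dual line for each upward step. This defines a $G$-equivariant Fell line bundle $\cL$ over $\cG$. Put
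\[A:=\mathrm C^\ast_{\rm r}(\cG,\cL).\]

The algebra $A$ is unital and separable. It is generated by $C(Y)$ and the sections over the arrows from a parent to a child. So it is an equivariant quotient of $\cT(E)$, where $E$ comes from the twisted graph with edge space $\dom\sigma$, with $s=\sigma$, and with $r$ the inclusion. For a tree $y$ pointed at its root, $\pi_y$ is the regular representation of $A$ at $y$. By (F2), (F3) and Lemma \ref{Lem:graph}, $A$ is nuclear and satisfies the UCT, and $G\acts A$ is amenable.

\begin{Cl}\label{Cl:min}
The groupoid $\cG$ is minimal, and $A$ is simple.
\end{Cl}
Let $O\subset\IY$ be an open set meeting $Y$, and pick an admissible $y\in O$. Choose $n$, a basic neighbourhood $U$ of $y|n$, and $\epsilon>0$, such that $gy'\in O$ whenever $y'|n\in\overline U$ and $d(g,e)\leq\epsilon$. The tree $y|n$ is $n$-admissible. By Lemma \ref{Lem:seed} and (D1), there is $j>\max\{n,1/\epsilon\}$ such that $P_j$ has level at most $n$ and forces $U$.

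Let $(T,o)$ be admissible. By $(\mathrm B_j)$ at $(o,e)$ and $(\mathrm A_j)$, some $gP_j$ with $d(g,e)\leq\epsilon$ occurs at a vertex $w$ whose incoming edge has no name of level at most $n$. Thus $w$ is the root of $(T,w)|n$, and $g^{-1}(T,v)|n\in U$ for a vertex $v$ of the occurrence. This vertex is reached from $o$ by a walk whose length and names are bounded in terms of $j$ alone. By compactness, every $(T,o)\in Y$ therefore has a vertex $v$ with $g^{-1}(T,v)|n\in\overline U$ for some $g$ with $d(g,e)\leq\epsilon$. So every orbit meets $O$. Trees with a root have trivial isotropy, and hence $A$ is simple by (F3).

\begin{Cl}\label{Cl:trace}
The algebra $A$ is stably finite.
\end{Cl}
By Lemma \ref{Lem:finite}, there is a finite $n$-admissible tree $F$. Reserve all its slots of level at most $n$, and take a free completion $T$. The edges leaving $F$ have only names of level greater than $n$. Let $\mu_n$ be the average of the point masses at $(T,v)$, $v\in F$.

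Let $f\in C_c(\dom\sigma)$. For all large $n$, the function $f$ vanishes unless the edge entering the base point has a name of level at most $n$. For such $n$,
\[\int f\,d\mu_n=\int\sum_{\sigma(y')=y}f(y')\,d\mu_n(y),\]
since both sides are the same sum over the edges of $F$. Both integrands are continuous on $Y$. So any weak-$\ast$ cluster point of $(\mu_n)_n$ is a $\cG$-invariant probability measure. Composing it with the conditional expectation onto $C(Y)$ gives a tracial state on $A$. This state is faithful by simplicity, which proves the claim.

\medskip
Take a free completion of a single vertex $o$ with no reserved slots, such that the $1$-filling at $o$ contains $e$. Let $Z$ now denote the product of the spaces $\CP^{m_j}$ over all its free edges, where $j$ is the level of the edge. For $\zeta\in Z$, let $T_\zeta$ be the admissible tree whose free edges are coloured by $\zeta$.

Choose $\zeta^0\in Z$ so that the edges leaving $o$ have distinct colours. An isomorphism $gT_{\zeta^0}\to T_{\zeta^0}$ must fix $o$ and each of these edges. Each of them has a single name, so
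\begin{equation}\label{eq:free}
gT_{\zeta^0}\not\cong T_{\zeta^0}\qquad\text{for }g\neq e.
\end{equation}
By Lemma \ref{Lem:graph}, the action on $A$ is pointwise outer.

Let $\Sigma\subset Y$ now denote the compact set where the edge entering the base point has the name $(e,1,0)$. Let $\cH$ be the restriction to $\Sigma$ of the semidirect product groupoid $\cG\rtimes G$. We also write $\cL$ for the induced line bundle, and put $D:=\mathrm C^\ast(\cH,\cL)$.

\begin{Cl}\label{Cl:Morita}
The groupoid $\cH$ is \'etale. The algebra $D$ is unital, simple, nuclear, satisfies the UCT, and is stably isomorphic to $A\rtimes G$.
\end{Cl}
Names of kind $(1,0)$ on an edge are $1$-separated. So the map $G\times\Sigma\to Y$, $(g,y)\mapsto gy$, is a local homeomorphism. The arrows of $\cG\rtimes G$ with source in $\Sigma$ form the space
\[W:=\{(\gamma,g,y)\in\cG\times G\times\Sigma:s(\gamma)=gy\}.\]
Both the projection $W\to G\times\Sigma$ and the range map $W\to Y$ are local homeomorphisms. The latter is surjective by Claim \ref{Cl:min}. Hence $\cH$ is \'etale, and $W$ is an equivalence between $\cG\rtimes G$ and $\cH$.

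One has $A\rtimes G\cong\mathrm C^\ast(\cG\rtimes G,\cL)$ \cite{KMQW}, and equivalent Fell bundles have Morita equivalent \Cs-algebras \cite{MW}. So the separable algebras $D$ and $A\rtimes G$ are stably isomorphic, and $D$ is nuclear by (F1). The groupoid $\cH$ is minimal because $\cG$ is. Put $v_0:=o(e,1,0)$. By (\ref{eq:free}), the unit $(T_{\zeta^0},v_0)\in\Sigma$ has trivial isotropy in $\cH$. The claim now follows from (F3).

\begin{Cl}\label{Cl:fin}
The unit of $D$ is finite.
\end{Cl}
Pull back the regular representation of $D$, on its Hilbert $C(\Sigma)$-module, along the continuous map $\zeta\mapsto(T_\zeta,v_0)$. The arrows of $\cH$ with source $(T_\zeta,v_0)$ are indexed, independently of $\zeta$, by
\[I:=\{(v,g):\text{the edge entering $v$ has the name }(g,1,0)\}.\]
Let $L_v$ be the line bundle over $Z$ assigned to the geodesic from $o$ to $v$. The pulled-back module is $\bigoplus_{(v,g)\in I}L_v\otimes L_{v_0}^\ast$. Tensoring with $L_{v_0}$, we obtain a unital action of $D$ on $\bigoplus_{(v,g)\in I}L_v$.

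For a free edge $\eta$, let $u_\eta$ be the first Chern class of the tautological bundle on the corresponding factor of $Z$. The other edges have constant colours. So $c_1(L_v)$ is the sum of the $u_\eta$ over the free edges between $o$ and $v$. Assign each $(v,g)\in I$ to the last of these free edges.

A free edge $\eta$ of level $j$ receives only pairs coming from its own name or from the occupied slots of the copy of $P_j$ directly below it. By (D2), it receives at most $m_j$ pairs. Given a finite $J\subset I$, let $n_\eta$ be the number of its elements assigned to $\eta$. Then $\prod_\eta u_\eta^{n_\eta}$ belongs to the monomial basis of the cohomology of $Z$, and it has a positive coefficient in $\prod_{(v,g)\in J}c_1(L_v)$. Lemma \ref{Lem:Euler} proves the claim.

\begin{Cl}\label{Cl:inf}
If $G$ is non-amenable, then $D$ is not stably finite.
\end{Cl}
Otherwise $D$ has a tracial state by (F4), and this gives an $\cH$-invariant probability measure $\tau$ on $\Sigma$. The local homeomorphisms $G\times\Sigma\leftarrow W\to Y$ cover $Y$ by charts from open subsets of $G\times\Sigma$. Two elements of $W$ with the same range differ by an arrow of $\cH$. As $\cH$ is \'etale, every change of charts is locally of the form
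\[(g,y)\mapsto(gc(y),\phi(y)),\]
where $c$ is continuous and $\phi$ is given by a bisection of $\cH$. Such maps preserve the product of a right Haar measure with $\tau$. So this product defines a nonzero Radon measure $\mu$ on $Y$.

Left translations multiply a right Haar measure by constants. Hence each element of $G$ multiplies $\mu$ by a constant, which must be $1$ because $Y$ is compact. An amenable $G$-space has an invariant probability measure only if $G$ is amenable. This proves the claim.

\medskip
Every projection in $(A\rtimes G)\otimes\IK$ is equivalent to one in some $\IM_k(A\rtimes G)$. By Claims \ref{Cl:Morita}, \ref{Cl:fin} and \ref{Cl:inf}, the action on $\IM_k(A)$ has all the required properties for large $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:AF}]
Run the construction with $X$ zero-dimensional, and with $m_j:=0$ in place of (D2). The argument up to and including Claim \ref{Cl:trace} is unaffected. Now $Y$ is zero-dimensional and $A=\mathrm C^\ast_{\rm r}(\cG)$.

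We first show that $\mathrm K_1(A)=0$. The algebra $A$ is the Cuntz--Pimsner algebra of $E$, whose Katsura ideal is $C_0(\dom\sigma)$. By the six-term exact sequence (\cite{Kat}, Theorem 8.6), $\mathrm K_1(A)$ is the group of all $f\in C_c(\dom\sigma,\IZ)$ such that
\begin{equation}\label{eq:flow}
f(y)=\sum_{\sigma(y')=y}f(y')\qquad\text{for all }y\in Y.
\end{equation}
Suppose that such an $f$ is nonzero. Choose $n$ so large that $f(y)$ depends only on $y|n$ and vanishes unless the edge entering the base point has a name of level at most $n$. Lemmas \ref{Lem:seed} and \ref{Lem:finite} give a finite $n$-admissible tree $F$, with a free completion $T$ as in Claim \ref{Cl:trace}, such that $f(T,v)\neq0$ for some $v\in F$. But induction from the leaves of $F$, using (\ref{eq:flow}), gives $f(T,v)=0$ for all $v\in F$. This is a contradiction.

Next we consider traces. Each orbit of $\cG$ is dense in the infinite space $Y$, hence infinite. An orbit with non-trivial isotropy contains exactly one periodic cycle of $\sigma$. So the union of these orbits has a Borel transversal with infinitely many disjoint copies under $\cG$, and it is null for every invariant probability measure. Therefore every tracial state on $A$ is determined by its restriction to $C(Y)$ \cite{Nes}. In particular, projections separate tracial states.

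Let $\cQ$ be the universal UHF-algebra. Then $A\otimes\cQ$ has real rank zero, stable rank one and strict comparison \cite{RorU}. Its $\mathrm K_1$-group vanishes, and its $\mathrm K_0$-group is a simple dimension group. By \cite{EHS}, it has the Elliott invariant of an infinite-dimensional unital simple AF-algebra. Unital simple separable nuclear $\cZ$-stable \Cs-algebras with the UCT are classified by this invariant (see \cite{CGS}). So $A\otimes\cQ$ is AF. The given action, tensored with the trivial action on $\cQ$, is amenable.
\end{proof}

We end with two remarks on the scope of the results.

\begin{Rem}
Tensoring the algebra of Theorem \ref{Thm:2} with $\cZ$ gives an amenable action of any exact $G$ on a unital stably finite classifiable \Cs-algebra. One cannot ask for an AF-algebra in this generality. A connected group acts trivially on $\mathrm K_0$, so it fixes every tracial state of a unital AF-algebra. Such an action is amenable only if the group is.
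\end{Rem}

\begin{Rem}
For exact $G$, take $X_0=X$ in the proof of Theorem \ref{Thm:1}. Then the finite projection $q$ is $G$-invariant. Cutting down by $q$ gives an amenable action on a unital simple separable nuclear \Cs-algebra which is finite but not stably finite. We do not know whether, for a countable non-amenable group, the unit of the crossed product can also be made finite.
\end{Rem}

\end{document}
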